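\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Constant mean curvature without symmetries]{Rigidity and condensation\\ with constant mean curvature\\ in manifolds without symmetries}
\author{Claude}
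\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Brendle's classification of closed embedded constant mean curvature hypersurfaces in warped products persists, on compact regions, under perturbations of the metric that may destroy every symmetry, provided the scalar curvature satisfies a radial monotonicity condition. Nothing is assumed about the stability, area or topology of the hypersurfaces, or about the size of their mean curvature. The result covers all metrics near a Reissner--Nordstr\"om metric, all metrics of constant scalar curvature near a deSitter--Schwarzschild metric, and the time slices of slowly rotating Kerr spacetimes. The method also gives a local Alexandrov theorem in every Riemannian manifold: there are no closed embedded constant mean curvature hypersurfaces near a non-critical point of the scalar curvature, and Ye's spheres are the only ones near a non-degenerate maximum point.
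\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
By Alexandrov's theorem \cite{Al}, a closed, connected, embedded hypersurface of $\R^n$ with constant mean curvature (CMC) is a sphere. What is known in curved spaces falls mostly into two groups.

\medskip

\noindent (i) In certain spaces with special structure, {\it all} closed embedded CMC hypersurfaces can be listed. Brendle \cite{Br} did this for a class of warped products containing the basic static models of General Relativity. His hypotheses were weakened in \cite{BFP}, quantitative versions appear in \cite{SX}, and radial densities are treated in \cite{BX,JS}. Maggi and Santilli \cite{MS} extended the theorem to sets of finite perimeter and derived a compactness theorem for almost-CMC boundaries. Brendle's method needs an exact conformal vector field and a curvature inequality that is saturated in the radial direction. Both can be lost under an arbitrarily small change of the metric.

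\medskip

\noindent (ii) In spaces without special structure, CMC foliations are {\it constructed} by perturbation, near a non-degenerate critical point of the scalar curvature by Ye \cite{Ye} and near infinity by Huisken and Yau \cite{HY}. Converse results concern restricted classes of hypersurfaces: stable ones \cite{HY,EK}, isoperimetric ones \cite{Dr,Na}, or, in Laurain's theorem \cite{La}, two-dimensional spheres whose area and diameter are controlled by the mean curvature. A basic obstacle to removing such restrictions is that long chains of spheres joined by small necks, which cannot be in equilibrium in $\R^n$, do exist in some curved spaces \cite{BM}.

\medskip

In this paper we obtain complete classifications, as in (i), in spaces as in (ii). The main results are the persistence of Brendle's theorem under perturbation (Theorem \ref{thm main}) and a local Alexandrov theorem in arbitrary Riemannian manifolds (Theorem \ref{thm local}). In both of them the deciding quantity is the scalar curvature, which we denote by $R$.

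Throughout, $n\ge3$, and a {\bf CMC hypersurface} is smooth, closed, connected and embedded. Its mean curvature $H$ is the sum of the principal curvatures.

\subsection{Perturbations of the Brendle class and the main theorem}
Following \cite{MS}, we write $(M,g)\in\B_n$ when
\[
M=N\times[0,\bar r)\,,\qquad g=dr\otimes dr+h(r)^2\,g_N\,,
\]
where $N$ is closed and connected, $\dim N=n-1$, $h$ is smooth and positive, and the following hold for a constant $\rho$:
\begin{enumerate}
\item[(H0)] $\Ric_N\ge(n-2)\,\rho\,g_N$;
\item[(H1)] $h'(0)=0<h''(0)$;
\item[(H2)] $h'(r)>0$ for $r>0$;
\item[(H3)] $\mathcal M:=2\,h''/h+(n-2)\,((h')^2-\rho)/h^2$ is non-decreasing;
\item[(H4)] $h\,h''+\rho-(h')^2>0$ for $r>0$.
\end{enumerate}
Brendle's theorem says that the slices $N_t=N\times\{t\}$ are the only CMC hypersurfaces in $M^\circ=N\times(0,\bar r)$.

The Jacobi operator of $N_t$ is $h^{-2}\{\Delta_N+(n-1)((h')^2-h\,h'')\}$. By (H4) and the Lichnerowicz bound $\lambda_1(N)\ge(n-1)\rho$, it is invertible on functions with zero mean. Suppose that $t$ ranges in a compact subinterval of $(0,\bar r)$ and that $\tilde g$ is close to $g$. The implicit function theorem then gives a unique small function $\psi_t$ on $N$, with zero mean, such that $\tilde N_t=\{r=t+\psi_t\}$ has constant mean curvature in $\tilde g$. Since $\pa_t\psi_t$ is also small, these {\bf perturbed slices} form a foliation.

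\begin{theorem}[Rigidity]\label{thm main}
Let $(M,g)\in\B_n$, let $W\subset M^\circ$ be an open neighborhood of a slab $K=N\times[a,b]$, and let $\Lambda>0$. There is a neighborhood $\mathcal U$ of $g$ in $C^\infty_{\rm loc}(W)$ with the following property. If the scalar curvature $\tilde R$ of a metric $\tilde g\in\mathcal U$ satisfies
\begin{equation}\label{SC}
|\nabla\tilde R|^2\le-\Lambda\,\pa_r\tilde R\qquad\mbox{on $W$}\,,
\end{equation}
then every CMC hypersurface of $(W,\tilde g)$ contained in $K$ is a perturbed slice.
\end{theorem}

Every metric in $\B_n$ satisfies $\pa_rR\le0$. The strict inequality characterizes those for which no condition on the perturbation is needed.

\begin{corollary}\label{cor open}
For $(M,g)\in\B_n$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\pa_rR<0$ on $M^\circ$;
\item[(ii)] for every slab $K\subset M^\circ$, the conclusion of Theorem \ref{thm main} holds for all metrics close enough to $g$.
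\end{enumerate}
\end{corollary}

\begin{remark}[Models in General Relativity]
Reissner--Nordstr\"om manifolds with non-zero charge satisfy (i). The deSitter--Schwarzschild manifolds do not. However, \eqref{SC} holds whenever $\tilde R$ is constant, so their rigidity persists among time-symmetric solutions of the vacuum constraints. Condition \eqref{SC} also holds for the Boyer--Lindquist slices of Kerr spacetimes with small angular momentum. See Appendix \ref{app}.
\end{remark}

\begin{remark}[Comparison with compactness]
It is observed in \cite{MS} that the compactness theorem proved there applies to isoperimetric sets of fixed volume for metrics $g_j\to g$. That theorem assumes that the perimeters converge and that the mean curvatures have a finite limit. For arbitrary CMC hypersurfaces neither is known in advance. The case $H\to\infty$ is the heart of Theorem \ref{thm main}, and it is the only case in which \eqref{SC} is used.
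\end{remark}

\subsection{Local rigidity in arbitrary manifolds}
Ye \cite{Ye} proved that a punctured neighborhood of a non-degenerate critical point of $R$ is foliated by CMC spheres. We prove the following converse.

\begin{theorem}[Local rigidity]\label{thm local}
Let $o$ be a point of a smooth Riemannian manifold.
\begin{enumerate}
\item[(a)] If $\nabla R(o)\ne0$, then some neighborhood of $o$ contains no CMC hypersurface.
\item[(b)] If $o$ is a non-degenerate local maximum of $R$, then every CMC hypersurface in a small enough neighborhood of $o$ is one of Ye's spheres.
\end{enumerate}
\end{theorem}

Part (a) removes the assumptions on dimension, topology, area and diameter from the theorem in \cite{La}. Combining the proofs of Theorems \ref{thm main} and \ref{thm local}, we also find open sets of metrics on a ball for which all CMC hypersurfaces are known.

\begin{theorem}\label{thm ball}
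Let $g=dr\otimes dr+h(r)^2g_{S^{n-1}}$ be a smooth metric on the ball $\{r<\bar r\}$, with $h'>0$, with $\pa_rR<0$ for $r>0$, and with $\pa_r^2R<0$ at the center. Let $b<\bar r$. For every metric close enough to $g$ in $C^\infty_{\rm loc}$, a neighborhood of $\{r\le b\}$ with one point removed is foliated by CMC spheres, and every CMC hypersurface in $\{r\le b\}$ is a leaf.
\end{theorem}

\subsection{Condensation of CMC hypersurfaces}
As $H\to\infty$, CMC hypersurfaces can converge to closed geodesics \cite{MP}, to minimal submanifolds \cite{MMP}, or to geodesic segments \cite{BM}. Our estimates give a necessary condition on every limit of this kind.

\begin{theorem}[Condensation]\label{thm condensation}
Let $\Om_j$ be domains in a fixed compact subset of a Riemannian manifold. Suppose that $\pa\Om_j$ has constant mean curvature $H_j\to+\infty$ with respect to the outer normal, and converges in Hausdorff distance to a set $\Gamma$. Then $\Gamma$ carries a symmetric tensor-valued measure $\sigma$ and a non-negative measure $\mu$, not both zero, such that $\tr\sigma\ge0$, $|\sigma|(\Gamma)\le C_n\,\tr\sigma(\Gamma)$, and
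\begin{equation}\label{balance}
\int_\Gamma\la\nabla X,d\sigma\ra=\int_\Gamma X(R)\,d\mu\qquad\mbox{for every vector field $X$}\,.
\end{equation}
\end{theorem}

\begin{remark}
Suppose that $\Gamma$ lies on a smooth embedded curve $\gamma$ with unit speed, and contains no critical point of $R$. Testing \eqref{balance} with fields that vanish on $\gamma$ gives $\sigma=\tau\,\gamma'\otimes\gamma'$ for a measure $\tau\ge0$. Then \eqref{balance} becomes $\nabla_{\gamma'}(\tau\gamma')+\mu\,\nabla R=0$, and $\tau\ne0$. This is the equation of a chain with tension $\tau$ and mass $\mu$ hanging in the force field $\nabla R$.
\end{remark}

\subsection{Strategy of proof and organization of the paper}
Let $H=(n-1)/\e$ be large. The ambient curvature exerts a force on each bubble of radius $\e$, and the Heintze--Karcher inequality says, roughly, that necks can only pull bubbles together. If the forces point inwards, no equilibrium should exist. The difficulty is that the relative size of this effect is $\e^2$ in general and $\e^4$ when $R$ is constant, while we have no information on the number of bubbles or on the shape of the necks.

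In Section \ref{section bubbles} we use the torsion function of the enclosed domain $\Om$ to assign to each $x\in\Om$ a model bubble with center $z(x)$, and we define a deficit that vanishes on model bubbles. The use of the torsion function goes back to Reilly \cite{Re}; in $\R^n$ it is used to locate centers in \cite{CM,MaP}. The model bubbles are those of \cite{Ye,PX,Na}.

Section \ref{section averaging} contains the main new tool, Theorem \ref{thm averaging}. It says that a local geometric integral over $\Om$ is the superposition of its values on the model bubbles, with an error {\it linear} in the deficit. The Cauchy--Schwarz inequality would give only the square root of the deficit, which is not enough. The proof consists of integrations by parts and involves no analysis of necks. In Section \ref{section virial} we deduce that the forces on the bubbles cannot all point inwards.

Section \ref{section warped} is about warped products and relies on the Reilly-type formula of Li and Xia \cite{LX}. We show that, where the leading term of the force vanishes, the next term points inwards. For asymptotically Schwarzschild three-manifolds, a related second order term was computed in \cite{CE}. We also treat the case of bounded $H$. The main theorems are proved in Section \ref{section proofs}.

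\subsection{Further directions}
The neighborhood $\mathcal U$ in Theorem \ref{thm main} is not explicit and depends on the slab. We do not obtain uniformity up to the horizon or at infinity, which would be needed to treat the whole Kerr exterior. Our integrations by parts use the smoothness of the hypersurface, and it would be interesting to work with sets of finite perimeter as in \cite{MS}. Finally, we expect, but do not prove, that $\sigma$ in Theorem \ref{thm condensation} is always positive semidefinite.

\section{Bubbles and torsion functions in Riemannian manifolds}\label{section bubbles}
In Sections \ref{section bubbles}--\ref{section virial}, $(M,g)$ is any Riemannian manifold, all domains lie in a fixed compact set, and $\e>0$ is small. Constants $C_n,c_n$ depend only on $n$. Other constants, and the required smallness of $\e$, may also depend on the compact set and on finitely many derivatives of $g$ and of the other smooth data. They never depend on the domain, and they are uniform along sequences of data converging in $C^\infty_{\rm loc}$. Functions called smooth in $\e$ are smooth up to $\e=0$. We write $|\Om|$ for volume and omit the volume element from integrals.

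\subsection{Model bubbles}
We recall the construction of \cite{Ye,PX,Na} in the form we need.

\begin{lemma}\label{lemma bubbles}
For each point $z$ there is a unique small pair $(\psi,F_\e(z))$ with the following properties. The function $\psi\in C^{2,1/2}$ is defined on the unit sphere of $T_zM$ and is orthogonal to linear functions, $F_\e(z)\in T_zM$, and the hypersurface $\omega\mapsto\exp_z(\e(1+\psi(\omega))\,\omega)$ satisfies
\begin{equation}\label{H bubble}
\e H=n-1+\la F_\e(z),\omega\ra\,.
\end{equation}
The pair is smooth in $(\e,z)$, $\psi=O(\e^2)$ in every $C^k$, and
\begin{equation}\label{force}
F_\e=-\frac{\e^3}{2(n+2)}\,\nabla R+\e^5\,G+O(\e^7)\,,
\end{equation}
where the vector field $G$ depends continuously on $g\in C^\infty_{\rm loc}$.
\end{lemma}

\begin{proof}
The metric $\e^{-2}[\exp_z(\e\,\cdot)]^*g$ is smooth in $(\e,z)$, also for $\e\le0$, and is Euclidean up to $O(\e^2)$. At $\e=0$ the linearization of \eqref{H bubble} is the isomorphism $(\psi,F)\mapsto-(\Delta+n-1)\psi-\la F,\omega\ra$, so the implicit function theorem applies. Changing the sign of $\e$ amounts to composing with $-{\rm id}$. By uniqueness, $F_\e$ is odd in $\e$.

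The geodesic sphere of radius $\e$ satisfies
\[
\e H=n-1-\frac{\e^2}3\,\Ric(\omega,\omega)-\frac{\e^3}4\,(\nabla_\omega\Ric)(\omega,\omega)+O(\e^4)\,.
\]
Passing to the graph of $\psi$ adds $-(\Delta+n-1)\psi+O(\e^4)$. By the Bianchi identity, the projection of $(\nabla_\omega\Ric)(\omega,\omega)$ on linear functions is $2\la\nabla R,\omega\ra/(n+2)$. This gives \eqref{force}.
\end{proof}

We call the domain $E_z$ bounded by this hypersurface the {\bf bubble} with center $z$. Near a non-degenerate critical point of $R$, the field $\e^{-3}F_\e$ has a unique zero $z_\e$, and $|\pa_\e z_\e|\le C\e$. The hypersurfaces $\pa E_{z_\e}$ therefore foliate a punctured neighborhood of that point. These are {\bf Ye's spheres}.

\subsection{Torsion functions}
Let $\Om$ be a domain with smooth boundary $\Si$ and outer unit normal $\nu$. Let $u$ solve
\[
\Delta u=n/\e\quad\mbox{in $\Om$}\,,\qquad u=0\quad\mbox{on $\Si$}\,.
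\]
In $\Om$ we set
\[
w=u/\e\,,\quad p=\nabla u\,,\quad S_0=\e\nabla^2u-g\,,\quad P=|p|^2-2w\,,\quad\theta=(1-P)/2\,.
\]
The function $P$ is the one used by Weinberger \cite{We}. On $\Si$ we set
\[
v=|p|\,,\qquad\kappa=\e H-(n-1)\,,\qquad ds=\e\,d\Hh^{n-1}\,.
\]
Thus $p=v\nu$ on $\Si$, and the divergence theorem reads $\int_\Om\e\,\Div J=\int_\Si\la J,\nu\ra\,ds$. We have
\begin{gather}
\tr S_0=0\,,\qquad\e\,\Div S_0=\e^2\,\Ric(p)\,,\qquad\e\nabla\theta=-S_0\,p\qquad\mbox{in $\Om$}\,,\label{interior}\\
S_0(\nu,\nu)=(n-1)(1-v)-\kappa\,v\,,\qquad1-v=\frac{2\theta}{1+v}\qquad\mbox{on $\Si$}\,.\label{boundary}
\end{gather}
The first identity in \eqref{boundary} follows from $\Delta u=\nabla^2u(\nu,\nu)+Hv$.

We say that $\Om$ is {\bf admissible} if $|p|\le3$ and $-3\le w\le0$. We say that it is an {\bf $\e$-CMC domain} if $\kappa\equiv0$.

\begin{lemma}\label{lemma admissible}
An $\e$-CMC domain is admissible, and its inradius is at most $2\e$.
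\end{lemma}

\begin{proof}
Let $d$ be the distance from $\Si$ in $\Om$. Along a minimizing segment issuing from $\Si$, the mean curvature $m$ of the parallel hypersurfaces satisfies $m(0)=(n-1)/\e$ and $m'\ge m^2/(n-1)-C$. So $m$ increases and blows up before time $2\e$. Hence $d\le2\e$, and $\Delta d\le-(n-1)/\e$ in the barrier sense. The maximum principle gives $-n\,d/(n-1)\le u\le0$. Therefore $-3\le w\le0$ and $v\le3/2$. By Bochner's formula,
\[
\frac{\e^2}2\,\Delta\big(|p|^2+w^2+4w\big)\ge n-C\e^2|p|^2+|p|^2+n\,w+2n\ge0\,.
\]
It follows that $|p|^2\le9/4-w^2-4w\le25/4$.
\end{proof}

\subsection{Centers and the deficit}
Let $u_z$ be the torsion function of $E_z$. In the coordinates $x=\exp_z(\e\xi)$, the function $u_z/\e$ is smooth in $(\e,z,\xi)$ and equals $(|\xi|^2-1)/2+O(\e^2)$. In particular, bubbles are admissible. We extend $u_z$ to $|\xi|\le4$, keeping the smoothness and the expansion.

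The map $(z,\xi)\mapsto(x,\nabla u_z(x))\in TM$ is the identity when $\e=0$. Hence every $(x,p)$ with $|p|\le3$ determines a unique nearby point $z=Z(\e,x,p)$ with $\nabla u_z(x)=p$. For this $z$, set
\[
w^*(\e,x,p)=u_z(x)/\e\,,\qquad Q^*(\e,x,p)=\e\nabla^2u_z(x)\,.
\]
The maps $Z$, $w^*$ and $Q^*$ are smooth. At $\e=0$ they equal $x$, $(|p|^2-1)/2$ and $g$.

For an admissible domain we define the {\bf center map} $z(x)=Z(\e,x,\nabla u(x))$, the deviations
\[
\de=w-w^*(\e,x,\nabla u)\,,\qquad S=\e\nabla^2u-Q^*(\e,x,\nabla u)\,,
\]
and the {\bf deficit}
\[
D(\Om)=\int_\Om|S|^2+\int_\Si\de^2\,ds\,.
\]
On a bubble, the center map is constant, $\de=0$ and $S=0$. In general,
\begin{equation}\label{S vs S0}
\mbox{$S_0-S$ and $\theta-\de$ are $\e$ times smooth functions of $(\e,x,p)$}\,.
\end{equation}

\begin{lemma}\label{lemma poincare}
If $\Om$ is admissible and $\tau>0$, then
\begin{equation}\label{poincare}
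\int_\Om\de^2\le C_n\,D(\Om)\,,\qquad\big|s(\Si)-n|\Om|\big|\le(\tau+C\e)\,s(\Si)+\frac{D(\Om)}\tau\,.
\end{equation}
In particular, $s(\Si)\le C_n(|\Om|+D(\Om))$.
\end{lemma}

\begin{proof}
By the chain rule, $\e\nabla\de+S\,\pa_pw^*$ is a function of $(\e,x,p)$ alone. This function vanishes when $u=u_z$, and every $(x,p)$ is attained by some $u_z$. Hence $\e|\nabla\de|\le C_n|S|$. The first estimate follows by integrating $\e\,\Div(\de^2p)=n\,\de^2+2\,\de\,\la\e\nabla\de,p\ra$.

For the second, note that $s(\Si)-n|\Om|=\int_\Si(1-v)\,ds$. By \eqref{boundary} and \eqref{S vs S0}, $|1-v|\le2|\de|+C\e\le\tau+\de^2/\tau+C\e$.
\end{proof}

\section{An averaging theorem}\label{section averaging}
A {\bf local functional} is an expression, defined on admissible domains, of the form
\[
\I(\Om)=\int_\Om\big(\alpha+\la\beta,S_0\ra\big)+\int_\Si\gamma\,ds\,,
\]
where $\alpha$ and $\beta$ are smooth in $(\e,x,p,w)$ and $\gamma$ is smooth in $(\e,x,\nu,v)$. By Lemma \ref{lemma poincare},
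\begin{equation}\label{crude}
|\I(\Om)|\le C\,\big(|\Om|+D(\Om)\big)\,.
\end{equation}
Fix a large integer $k=k(n)$. We denote by $\|\I\|_\Om$ the supremum over $x\in\overline\Om$ of the $C^k$-norms of $\alpha,\beta,\gamma$ at $\e=0$, taken in the variables other than $x$. We also set
\[
[\I](\Om)=\I(\Om)-\int_\Om\frac{\I(E_{z(x)})}{|E_{z(x)}|}\,,\qquad\E(\Om)=D(\Om)+\int_\Om|F_\e(z(x))|\,.
\]

\begin{theorem}[Averaging]\label{thm averaging}
If $\I$ is a local functional and $\Om$ is an $\e$-CMC domain, then
\[
\big|[\I](\Om)\big|\le\big(C_n\|\I\|_\Om+C\e\big)\,\E(\Om)+C\e^5\,|\Om|\,.
\]
\end{theorem}

\begin{proof}
Until the last paragraph, $\Om$ is an arbitrary admissible domain.

\medskip

\noindent{\it Negligible terms}: We call an expression {\it negligible} if it equals $\e\,\I'(\Om)+\mathcal R$, where $\I'$ is a local functional independent of $\Om$ and
\[
|\mathcal R|\le C_n\,\|\I\|_\Om\,\Big(D(\Om)+\int_\Si|\kappa|\,ds\Big)\,.
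\]
We claim that there is a smooth function $\bar\alpha$ on $M$ such that
\begin{equation}\label{claim}
\I(\Om)-\int_\Om\bar\alpha(z(x))\quad\mbox{is negligible}\,.
\end{equation}
We may assume that $\alpha,\beta,\gamma$ do not depend on $\e$, and we may replace $\bar\alpha(z(x))$ by $\bar\alpha(x)$. Both changes are $\e$ times local functionals.

Every coefficient introduced below is obtained from $\alpha,\beta,\gamma$ by a linear, $O(n)$-equivariant operation, continuous in $C^\infty$, performed in each tangent space. It is therefore smooth in $x$, and the finitely many fiber derivatives that we use are bounded by $C_n\|\I\|_\Om$.

The integral over $\Om$ of a quadratic form in $(\theta,S_0)$ with such coefficients is negligible. Indeed, by \eqref{S vs S0} it differs from the same form in $(\de,S)$ by $\e$ times a local functional, and the latter form is bounded using \eqref{poincare}. The same holds for multiples of $\theta^2$ on $\Si$. We write $\simeq$ for equality of integrals, or of integrands, up to negligible terms. By \eqref{boundary}, $S_0(\nu,\nu)$ can be replaced on $\Si$ by $(n-1)\,\theta$.

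\medskip

\noindent{\it Normal form}: Since $w<0$ in $\Om$ and $v>0$ on $\Si$, we have $P>0$. The vector $y=p/\sqrt P$ lies in the closed unit ball $\mathbb B$ of $T_xM$, and $y=\nu$ on $\Si$. Let $\chi=\chi(P)$ be a cutoff supported in $(1/2,2)$ and equal to $1$ near $P=1$.

On the support of $\chi$, the pair $(y,\theta)$ is a system of coordinates for $(p,w)$. By Taylor's formula, a smooth function of $(p,w)$ can be written as $\chi\,\Phi_0(y)+\chi\,\Phi_1(y)\,\theta+\Phi_2(p,w)\,\theta^2$ with smooth $\Phi_i$. The same applies to functions of $(\nu,v)$. Hence
\begin{equation}\label{normal form}
\I(\Om)\simeq\int_\Om\chi\,\big(\alpha_0+\alpha_1\theta+\la\beta_0,S_0\ra\big)+\int_\Si\chi\,(\gamma_0+\gamma_1\theta)\,ds\,,
\end{equation}
with coefficients depending on $(x,y)$. We shall remove them by subtracting identities $\int_\Om\e\,\Div J-\int_\Si\la J,\nu\ra\,ds=0$.

Write $\pa_i=\pa/\pa y^i$. From
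\[
\e\nabla y=P^{-1/2}\big(g+S_0-S_0y\otimes y\big)\,,\qquad\e\nabla P=2\,S_0\,p\,,
\]
we obtain, for every smooth $\Phi(x,y)$,
\begin{equation}\label{chain}
\e\nabla_i(\chi\,\Phi)=\chi\,\pa_i\Phi+L_i(\theta,S_0)+\e\,\Phi_i'\,.
\end{equation}
Here $L_i$ is linear and homogeneous in $(\theta,S_0)$, and both $\Phi_i'$ and the coefficients of $L_i$ are smooth in $(x,p,w)$.

\medskip

\noindent{\it Removal of $\alpha_0$ and $\gamma_0$}: Set
\[
\bar\alpha(x)=\frac1{|\mathbb B|}\Big(\int_{\mathbb B}\alpha_0+\int_{\pa\mathbb B}\gamma_0\Big)\,.
\]
Solving a Neumann problem, we find $V(x,y)$ with $\pa_iV^i=\alpha_0-\bar\alpha$ in $\mathbb B$ and $\la V,y\ra=-\gamma_0$ on $\pa\mathbb B$. We take $J=\chi V$. By \eqref{chain}, this replaces $\alpha_0$ by $\bar\alpha$ and $\gamma_0$ by zero, at the cost of changing $\alpha_1$ and $\beta_0$.

\medskip

\noindent{\it Removal of $\beta_0$}: On $\mathbb B$ we decompose
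\[
\beta_0^{jk}=\pa_j\phi^k+\pa_iA^{ijk}\,,\qquad A^{ijk}=-A^{jik}\,,\qquad y_i\,A^{ijk}=0\quad\mbox{on $\pa\mathbb B$}\,.
\]
This is the Hodge decomposition. For each $k$, a Neumann problem gives $\phi^k$ such that the remainder is divergence free and tangent to $\pa\mathbb B$. Then $A$ exists because $H^{n-1}(\mathbb B,\pa\mathbb B)=0$, and we take the solutions of least $L^2$-norm.

Let $\Xi^{ij}=y^i\phi^j-\phi^iy^j$ and $\mathcal K^j=\pa_i\Xi^{ij}$, so that $\pa_j\mathcal K^j=0$. We take
\[
J^i=\chi\,\Big(A^{ijk}(S_0)_{jk}+(S_0\phi)^i-\Xi^{ij}(S_0y)_j-\theta\,\mathcal K^i\Big)\,.
\]
In $\e\,\Div J$, derivatives of $S_0$ occur only through its curl and its divergence. By the Ricci identity and \eqref{interior}, both give $\e^2$ times a curvature term linear in $p$. The terms $L_i$ in \eqref{chain} give quadratic forms in $(\theta,S_0)$. Using $\e\nabla\theta=-S_0p$, the skew-symmetry of $\Xi$ and the symmetry of $S_0$, we find
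\[
\e\,\Div J\simeq\chi\,\big(\la\beta_0,S_0\ra-S_0(\mathcal K,y)+S_0(\mathcal K,y)\big)=\chi\,\la\beta_0,S_0\ra\,.
\]
On $\Si$ we have $y=\nu$, so all the tangential components of $S_0$ cancel:
\[
\la J,\nu\ra=\chi\,\big(\la\phi,\nu\ra\,S_0(\nu,\nu)-\theta\,\la\mathcal K,\nu\ra\big)\simeq\chi\,\theta\,\la(n-1)\phi-\mathcal K,\nu\ra\,.
\]
Thus $\beta_0$ is removed at the cost of changing $\gamma_1$.

\medskip

\noindent{\it Removal of $\alpha_1$ and $\gamma_1$}: We solve the coercive Robin problem
\[
\pa_i\pa_i\zeta=\alpha_1\quad\mbox{in $\mathbb B$}\,,\qquad y^i\pa_i\zeta+(n-1)\,\zeta=-\gamma_1\quad\mbox{on $\pa\mathbb B$}\,,
\]
and take $J=\chi\,(\theta\,\pa\zeta+\zeta\,S_0y)$. Since $\tr S_0=0$, the same rules give
\[
\e\,\Div J\simeq\chi\,\alpha_1\theta\,,\qquad\la J,\nu\ra\simeq-\chi\,\gamma_1\theta\,.
\]
Only $\int_\Om\chi\,\bar\alpha$ now remains in \eqref{normal form}. As $1-\chi$ is a smooth multiple of $\theta^2$, this proves \eqref{claim}.

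\medskip

\noindent{\it Conclusion of the proof}: We apply \eqref{claim} to $\I$, then to the resulting $\I'$, and so on, five times in all. The last local functional carries a factor $\e^5$, and we bound it by \eqref{crude}. This gives a function $\hat\alpha_\e$ on $M$ such that, for every admissible domain,
\[
\Big|\I(\Om)-\int_\Om\hat\alpha_\e(z(x))\Big|\le\big(C_n\|\I\|_\Om+C\e\big)\Big(D(\Om)+\int_\Si|\kappa|\,ds\Big)+C\e^5|\Om|\,.
\]
On the bubble $E_z$ we have $D=0$ and $|\kappa|\le|F_\e(z)|$. Hence
\[
\Big|\frac{\I(E_z)}{|E_z|}-\hat\alpha_\e(z)\Big|\le\big(C_n\|\I\|_{E_z}+C\e\big)\,|F_\e(z)|+C\e^5\,.
\]
On an $\e$-CMC domain we have $\kappa=0$, and $\|\I\|_{E_{z(x)}}\le\|\I\|_\Om+C\e$ for $x\in\Om$. The theorem follows from the last two displays.
\end{proof}

\section{A virial inequality}\label{section virial}
To a smooth $2$-tensor $A$ on $M$ we associate the local functional
\[
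\T_A(\Om)=\int_\Si\big(\tr A-A(\nu,\nu)\big)\,ds-(n-1)\int_\Om\tr A\,,
\]
which depends only on the symmetric part $A^{\rm sym}$ of $A$.

\begin{lemma}\label{lemma stress}
Let $\Om$ be an $\e$-CMC domain, $\varphi$ a smooth function that is non-negative on $\Om$, and $X$ a smooth vector field. Then
\begin{gather}
\big|[\T_A](\Om)\big|\le\Big(C_n\sup_\Om|A^{\rm sym}|+C\e\Big)\,\E(\Om)+C\e^5|\Om|\,,\label{T1}\\
[\T_{\varphi g}](\Om)\ge c_n\,\Big(\inf_\Om\varphi\Big)\,D(\Om)-C\e\,\E(\Om)-C\e^5|\Om|\,,\label{T2}\\
\Big|[\T_{\nabla X}](\Om)+\frac1\e\int_\Om\la F_\e,X\ra(z(x))\Big|\le C\e\,\E(\Om)\,.\label{T3}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{T1} is a case of Theorem \ref{thm averaging}.

\medskip

\noindent{\it Proof of \eqref{T2}}: On any admissible domain, apply the divergence theorem to $\varphi\,S_0p$ and to $\varphi\,p$. By \eqref{interior}, \eqref{boundary} and $v(1-v)=(1-v)-(1-v)^2$,
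\begin{align*}
\T_{\varphi g}={}&\int_\Om\varphi\,|S_0|^2+(n-1)\int_\Si\varphi\,(1-v)^2\,ds+\int_\Si\varphi\,\kappa\,v^2\,ds\\
&+\e\int_\Om\Big((n-1)\la\nabla\varphi,p\ra+S_0(\nabla\varphi,p)+\e\,\varphi\,\Ric(p,p)\Big)\,.
\end{align*}
By \eqref{S vs S0} there is a local functional $\I$ such that
\[
\T_{\varphi g}=\int_\Om\varphi\,|S|^2+4(n-1)\int_\Si\frac{\varphi\,\de^2}{(1+v)^2}\,ds+\int_\Si\varphi\,\kappa\,v^2\,ds+\e\,\I\,.
\]
On an $\e$-CMC domain the third term vanishes. On $E_z$ the first two terms vanish. The third is $O(\e\,|F_\e(z)|\,|E_z|)$, because $\kappa=\la F_\e(z),\omega\ra$ is odd in $\omega$. We obtain \eqref{T2} by applying Theorem \ref{thm averaging} to $\I$.

\medskip

\noindent{\it Proof of \eqref{T3}}: The first variation formula gives $\T_{\nabla X}=\e^{-1}\int_\Si\kappa\,\la X,\nu\ra\,ds$, which is zero on an $\e$-CMC domain. On $\pa E_z$ we have
\[
\la X,\nu\ra\,ds=\e^n\,\big(\la X(z),\omega\ra+\e\,\la\nabla_\omega X,\omega\ra+O(\e^2)\big)\,d\omega\,.
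\]
The middle term is even in $\omega$, and $|E_z|=\e^n|\mathbb B|\,(1+O(\e^2))$. Hence
\begin{equation}\label{T bubble}
\frac{\T_{\nabla X}(E_z)}{|E_z|}=\frac1\e\,\la F_\e,X\ra(z)+O\big(\e\,|F_\e(z)|\big)\,,
\end{equation}
and \eqref{T3} follows.
\end{proof}

\begin{theorem}[Virial inequality]\label{thm virial}
Let the metrics $g_j$ and the vector fields $X_j$ converge in $C^\infty_{\rm loc}$, and let $\Om_j$ be $\e_j$-CMC domains for $g_j$ with $\e_j\to0$. Set $\varphi_j=\Div X_j/n$, and assume that
\[
\liminf_{j\to\infty}\,\inf_{\Om_j}\varphi_j>0\,,\qquad\lim_{j\to\infty}\,\sup_{\Om_j}\big|(\nabla X_j)^{\rm sym}-\varphi_j\,g_j\big|=0\,.
\]
Then there is $c>0$ such that, as $j\to\infty$,
\begin{equation}\label{virial}
c\,D(\Om_j)+\frac1{\e_j}\int_{\Om_j}\la F_{\e_j},X_j\ra(z(x))\le o(1)\int_{\Om_j}|F_{\e_j}(z(x))|+C\e_j^5\,|\Om_j|\,.
\end{equation}
All quantities are computed with respect to $g_j$.
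\end{theorem}

\begin{proof}
Write $\nabla X_j=\varphi_j\,g_j+A_j$. Apply \eqref{T3} to $X_j$, \eqref{T2} to $\varphi_j$ and \eqref{T1} to $A_j$. The resulting term $o(1)\,D(\Om_j)$ is absorbed on the left.
\end{proof}

\section{Heintze--Karcher inequalities near the Brendle class}\label{section warped}
In this section $(M,g)\in\B_n$, $f=h'(r)$ and $X=h\,\pa_r$, so that $\nabla X=f\,g$. We write $\xi_N$ for the part of a vector $\xi$ tangent to the slices. Boundary integrals with no measure indicated are taken with respect to $\Hh^{n-1}$. Direct computations (compare \cite[Proposition 2.1]{Br}) give
\begin{gather}
T:=f\,\Ric-\nabla^2f+(\Delta f)\,g=f\,\big(\Ric_N-(n-2)\rho\,g_N\big)+\frac{h^3}2\,\mathcal M'\,g_N\ge0\,,\label{substatic}\\
R=\frac{R_N-(n-1)(n-2)\rho}{h^2}-(n-1)\,\mathcal M\,,\label{scalar}\\
\frac{h^2}2\,\mathcal M'=h\,h'''-h'h''+(n-2)\,\frac{h'}h\,\big(h\,h''+\rho-(h')^2\big)\,.\label{Mprime}
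\end{gather}
By \eqref{scalar} and (H0)--(H3), $\pa_rR\le0$. If equality holds at a point of $M^\circ$, then $\mathcal M'=0$ and $R_N$ attains its minimum there. So $\nabla R=0$ at that point.

\subsection{The weighted torsion problem}
For a function $\phi$ we set
\[
B=\nabla^2(f\phi)-\phi\,\nabla^2f=f\,\nabla^2\phi+df\otimes d\phi+d\phi\otimes df\,.
\]
Regarding $B$ as an endomorphism, the Ricci identity gives
\begin{equation}\label{curl}
(\nabla_VB)V'-(\nabla_{V'}B)V=\mathcal C_{\nabla\phi}(V,V')\,,
\end{equation}
where
\[
\mathcal C_\xi(V,V')=f\,{\rm Rm}(V,V')\xi-\la V,\xi\ra\,\nabla_{V'}\nabla f+\la V',\xi\ra\,\nabla_V\nabla f\,.
\]
The trace of $V\mapsto\mathcal C_\xi(V,V')$ is $T(\xi,V')$. These identities hold for any metric, with $T$ defined by the first expression in \eqref{substatic}.

\begin{lemma}\label{lemma radial}
If $\mathcal C_\xi=0$ at a point of $(M^\circ,g)$, then $\xi_N=0$.
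\end{lemma}

\begin{proof}
Suppose that $\xi_N\ne0$. From $T(\xi,\xi)=0$ and \eqref{substatic} we get $\mathcal M'=0$. Moreover,
\[
0=\la\mathcal C_\xi(\pa_r,\xi_N),\pa_r\ra=\big(h'''-h'h''/h\big)\,|\xi_N|^2\,.
\]
By \eqref{Mprime}, this contradicts (H2) and (H4).
\end{proof}

By (H1) there are arbitrarily small $a_0>0$ with $h\,h''>(h')^2$ at $a_0$. Let $\tilde g$ be a metric equal to $g$ near $N_{a_0}$. Let $\Om\subset\{r>a_0\}$ be a relatively compact domain whose boundary is either a smooth hypersurface $\Si\subset\{r>a_0\}$ or $\Si\cup N_{a_0}$. Terms on $N_{a_0}$ are omitted in the first case. With respect to $\tilde g$, and still with $f=h'(r)$, we solve
\begin{equation}\label{weighted problem}
\Div(f^2\nabla\phi)=n\,f\ \mbox{ in $\Om$}\,,\qquad\phi=0\ \mbox{ on $\Si$}\,,\qquad f^2\pa_r\phi=h\ \mbox{ on $N_{a_0}$}\,.
\end{equation}
The next lemma is a form of the identity in \cite{LX}.

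\begin{lemma}\label{lemma LX}
Let $q=f\,\pa_\nu\phi$ and $\mathcal V=n\int_\Om f+\int_{N_{a_0}}h$. Then $\int_\Si f\,q=\mathcal V$ and, with $B$ and $T$ computed in $\tilde g$,
\begin{equation}\label{LX}
\int_\Om\Big(f\,|B-\tilde g|^2+f^2\,T(\nabla\phi,\nabla\phi)\Big)+\int_\Si H\,f\,q^2\le(n-1)\,\mathcal V\,.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows by integrating \eqref{weighted problem}. We have $\tr B=n$, and the symmetric part of $\nabla(f^2\nabla\phi)$ is $fB$. By the trace of \eqref{curl}, the field $J=f^2(B\nabla\phi-n\nabla\phi)$ satisfies
\[
\Div J=f\,|B-\tilde g|^2-n(n-1)\,f+f^2\,T(\nabla\phi,\nabla\phi)\,.
\]
On $\Si$ we have $\la J,\nu\ra=-Hfq^2$. On $N_{a_0}$ the derivative $\pa_r\phi$ is constant. Hence $B(\pa_r,\xi)=(h''-(h')^2/h)\,\xi(\phi)$ for tangent vectors $\xi$, and the tangential trace of $B$ is $f\,\Delta_{N_{a_0}}\phi+n-1$. Therefore
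\[
-\int_{N_{a_0}}\la J,\pa_r\ra=\int_{N_{a_0}}\Big((n-1)\,h-f^2\,\Big(h''-\frac{(h')^2}h\Big)\,|(\nabla\phi)_N|^2\Big)\le(n-1)\int_{N_{a_0}}h\,.
\]
The divergence theorem gives \eqref{LX}.
\end{proof}

\subsection{The second term of the force}

\begin{lemma}\label{lemma G}
If $z\in M^\circ$ and $\pa_rR(z)=0$, then the field $G$ in \eqref{force} satisfies $\la G,X\ra(z)>0$.
\end{lemma}

\begin{proof}
Since $\nabla R(z)=0$, we have $F_\e(z)=\e^5G(z)+O(\e^7)$. We apply Lemma \ref{lemma LX} with $\tilde g=g$ and $\Om=E_z$. In the coordinates $x=\exp_z(\e\xi)$, the function $\phi/\e^2$ is smooth in $(\e,\xi)$ and equals $(|\xi|^2-1)/(2f(z))$ at $\e=0$. In particular $B$ is smooth in $(\e,\xi)$, and $\hat q=q/\e$ is bounded. Using $T\ge0$, the inequality $\hat q-\hat q^2\le1-\hat q$, and \eqref{T bubble}, we get
\begin{align*}
\int_{E_z}f\,|B-g|^2&\le\int_{\pa E_z}f\,\big((n-1)(\hat q-\hat q^2)-\kappa\,\hat q^2\big)\,ds\\
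&\le\T_{fg}(E_z)+C\e^5|E_z|\le\big(\e^4\,\la G,X\ra(z)+C\e^5\big)\,|E_z|\,.
\end{align*}
Suppose that $\la G,X\ra(z)\le0$. Then the Taylor coefficients of $B-g$ of orders $0$, $1$ and $2$ in $\e$ vanish for $|\xi|<1$. Hence $\nabla B=O(\e^2)$ at $\exp_z(\e\xi)$. At the same point, $\nabla\phi=\e\,\xi/f(z)+O(\e^2)$. Dividing \eqref{curl} by $\e$ and letting $\e\to0$, we find $\mathcal C_\xi=0$ for all $\xi\in T_zM$. This contradicts Lemma \ref{lemma radial}.
\end{proof}

\subsection{Bounded mean curvature}
Let $K=N\times[a,b]\subset M^\circ$, and let $g_j\to g$ smoothly near $K$. Using a cutoff, we may assume that $g_j=g$ outside a slightly larger slab, and we choose $a_0$ below that slab.

Let $\Si_j\subset K$ be a CMC hypersurface for $g_j$. Every loop in $M^\circ$ can be deformed off $K$, so $\Si_j$ separates $\{r>a_0\}$ into two components. Let $\Om_j$ be the one disjoint from $\{r>b\}$. Its boundary is $\Si_j$ or $\Si_j\cup N_{a_0}$. Comparison with a slice at a maximum point of $r|_{\Si_j}$ gives $H_j\ge c>0$ with respect to the outer normal $\nu_j$.

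\begin{theorem}\label{thm bounded}
If $H_j$ is bounded, then a subsequence of $\Si_j$ converges smoothly, with multiplicity one, to a slice.
\end{theorem}

\begin{proof}
We pass to subsequences without further mention, and assume that $H_j\to\lambda>0$.

\medskip

\noindent{\it Integral estimates}: With respect to $g_j$ we have $\nabla X=f\,g_j+o(1)$ uniformly. The first variation formula gives
\[
\int_{\Si_j}\big((n-1)\,f+o(1)\big)=H_j\,\mathcal V_j+o(1)\,.
\]
So the areas are bounded, and $(n-1)\int_{\Si_j}f=H_j\mathcal V_j+o(1)$.

Let $\phi_j$ solve \eqref{weighted problem} in $\Om_j$, and extend it by zero across $\Si_j$. Testing the equation with $\phi_j$, and using the Poincar\'e and trace inequalities on $N\times(a_0,b)$, we see that $\phi_j$ is bounded in $H^1$. By \eqref{substatic}, the tensor $T$ of $g_j$ is at least $-o(1)$. Set $\bar q=(n-1)/\lambda$. Expanding the square and using $\int_{\Si_j}fq_j=\mathcal V_j$, we get
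\[
H_j\int_{\Si_j}f\,(q_j-\bar q)^2=H_j\int_{\Si_j}f\,q_j^2-(n-1)\,\mathcal V_j+o(1)\,.
\]
Therefore \eqref{LX} yields
\begin{equation}\label{small deficit}
\int_{\Om_j}|B_j-g_j|^2+\int_{\Si_j}(q_j-\bar q)^2\to0\,.
\end{equation}
The fields $Y_j=f^2\nabla\phi_j$ are thus bounded in $H^1(\Om_j)$, and $Y_j=f\,q_j\,\nu_j$ on $\Si_j$.

\medskip

\noindent{\it The limit}: The area measures of $\Si_j$ converge to a measure $\mu$. By the monotonicity formula, $\mu\ne0$, the hypersurfaces $\Si_j$ converge to ${\rm spt}\,\mu$ in Hausdorff distance, and ${\rm spt}\,\mu$ has zero volume. Hence $1_{\Om_j}\to1_U$ a.e., where $U$ is a union of components of $\{r>a_0\}\setminus{\rm spt}\,\mu$.

By elliptic estimates, $\phi_j\to\phi$ locally smoothly in $U$, and up to $N_{a_0}$ when this is part of the boundary. By \eqref{small deficit}, the limit satisfies $B=g$. By \eqref{curl} and Lemma \ref{lemma radial}, the field $Y=f^2\nabla\phi$ has $Y_N=0$.

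Let $\Theta(x,Y)$ be a smooth vector-valued function with compact support in $Y$. The functions $1_{\Om_j}\Div[\Theta(x,Y_j)]$ are bounded in $L^2$ and converge a.e. Consequently,
\begin{equation}\label{flux}
\int_{\pa\Om_j}\la\Theta(x,Y_j),\nu_j\ra\to\int_U\Div[\Theta(x,Y)]\,.
\end{equation}
Fix a smooth compactly supported function $\eta$ equal to $1$ on $[0,2\,\bar q\,\max_Kf]$. With $\Theta=\eta(|Y|)\,|Y_N|^2\,Y$, the right side of \eqref{flux} is zero, and so is the limit of the integral over $N_{a_0}$. By \eqref{small deficit} we obtain
\begin{equation}\label{normals}
\int_{\Si_j}|(\nu_j)_N|^2\to0\,.
\end{equation}

\medskip

\noindent{\it The limit is a slice}: Let $V$ be a field tangent to the slices and compactly supported in $\{r>a_0\}$. By \eqref{normals}, $\int_U\Div V=0$. So $1_U$ is a.e.\ a function of $r$. Next, the first variation formula for $\zeta\,\pa_r$, together with \eqref{normals}, gives
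\[
\int(n-1)\,\frac fh\,\zeta\,d\mu=\lambda\int_U\Div(\zeta\,\pa_r)\qquad\mbox{for all $\zeta\in C^\infty_c(\{r>a_0\})$}\,.
\]
Thus $1_U$ is non-increasing in $r$, and it is not constant since $\mu\ne0$. It follows that, for some $t$,
\[
U=\{a_0<r<t\}\,,\qquad\mu=\frac{h(t)}{\bar q\,f(t)}\,\Hh^{n-1}\llcorner N_t\,.
\]

\medskip

\noindent{\it Multiplicity one}: The function $\phi$ is radial and solves the equation and the Neumann condition in \eqref{weighted problem}. Hence $Y=X$. We use \eqref{flux} with $\Theta=\eta(|Y|)\,|Y|^2\,\zeta(r)\,\pa_r$, where $\zeta=1$ near $t$ and $\zeta=0$ near $a_0$, and where $\eta$ is also required to equal $1$ at $h(t)$. The right side is $h(t)^2\,\Hh^{n-1}(N_t)$. By \eqref{small deficit}, the left side has the same limit as
\[
\bar q^{\,2}\int_{\Si_j}\zeta f^2\la\pa_r,\nu_j\ra=\bar q^{\,2}\int_{\Om_j}\Div(\zeta f^2\pa_r)\,,
\]
which is $\bar q^{\,2}f(t)^2\,\Hh^{n-1}(N_t)$. So $\bar q\,f(t)=h(t)$, and $\mu=\Hh^{n-1}\llcorner N_t$.

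Thus $\Si_j$ converges as a varifold, with bounded mean curvature, to a smooth hypersurface with multiplicity one. By Allard's theorem \cite{All} and elliptic regularity, the convergence is smooth.
\end{proof}

\section{Rigidity and condensation theorems}\label{section proofs}

\begin{proof}[Proof of Theorem \ref{thm main}]
If the theorem fails, there are metrics $g_j\to g$ satisfying \eqref{SC}, and CMC hypersurfaces $\Si_j\subset K$ that are not perturbed slices. If $H_j$ is bounded along a subsequence, then Theorem \ref{thm bounded} shows that some $\Si_j$ are arbitrarily small graphs over slices. This contradicts the uniqueness of $\psi_t$. So $\e_j=(n-1)/H_j\to0$.

As in Lemma \ref{lemma admissible}, an inward segment minimizing the distance from $\Si_j$ has length at most $2\e_j$. Hence $N_{a_0}$ is not part of $\pa\Om_j$, and $\Om_j\subset K$ is an $\e_j$-CMC domain. Since $\nabla X=f\,g_j+o(1)$ and $\min_Kf>0$, Theorem \ref{thm virial} applies with $X_j=X$.

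Let $K'\subset W$ be a small compact neighborhood of $K$. For large $j$ it contains all the centers $z(x)$. Let $R_j$ and $G_j$ correspond to $g_j$. By \eqref{SC}, $X(R_j)\le0$. By Lemma \ref{lemma G} and continuity, there are $c>0$ and a neighborhood of $K'\cap\{X(R)=0\}$ on which $\la G_j,X\ra\ge c$ for large $j$. On the rest of $K'$ we have $X(R_j)\le-c$, after decreasing $c$. In both regions, \eqref{force} gives
\[
\frac1{\e_j}\,\la F_{\e_j},X\ra\ge c'\,\big(\e_j^2\,|X(R_j)|+\e_j^4\big)
\]
for some $c'>0$. On the other hand, \eqref{force} and \eqref{SC} give
\[
|F_{\e_j}|\le C\e_j^3\,|X(R_j)|^{1/2}+C\e_j^5\le C\,\big(\e_j^2\,|X(R_j)|+\e_j^4\big)\,.
\]
Inserting these bounds in \eqref{virial}, we obtain $\e_j^4\,|\Om_j|\le C\e_j^5\,|\Om_j|$, which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor open}]
If (i) holds, then on a relatively compact neighborhood of $K$ all metrics close to $g$ satisfy \eqref{SC} with a fixed $\Lambda$. So (ii) follows from Theorem \ref{thm main}.

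If $\pa_rR(z)=0$ at some $z\in M^\circ$, then $z$ is a critical point of $R$. Let $\zeta$ be a smooth function equal to ${\rm dist}(z,\cdot)^4$ near $z$. For the metric $e^{2\tau\zeta}g$, the point $z$ is still critical for the scalar curvature, and the Hessian at $z$ changes by a non-zero multiple of $\tau g$. It is therefore non-degenerate for all small $\tau\ne0$. Ye's spheres near $z$ show that (ii) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm local}]
Let $\Si_j$ be CMC hypersurfaces shrinking to $o$. They bound domains $\Om_j$ shrinking to $o$. Comparison with an enclosing geodesic sphere shows that these are $\e_j$-CMC domains with $\e_j\to0$. We use normal coordinates $x$ centered at $o$.

\medskip

\noindent{\it Proof of (a)}: Let $X=x-\nabla R(o)$. Since $\nabla X=g$ at $o$, Theorem \ref{thm virial} applies. Near $o$, \eqref{force} gives $\e^{-1}\la F_\e,X\ra\ge c\,\e^2$ and $|F_\e|\le C\e^3$. This contradicts \eqref{virial}.

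\medskip

\noindent{\it Proof of (b)}: It suffices to show that $\Si_j$ is one of Ye's spheres for large $j$. Let $X=x$. Near $o$,
\begin{equation}\label{nondeg}
X(R)\le-c\,|x|^2\,,\qquad|X|+|\nabla R|\le C\,|x|\,.
\end{equation}
By \eqref{force},
\[
\e^{-1}\la F_\e,X\ra(z)\ge c\,\e^2|z|^2-C\e^4|z|\,,\qquad|F_\e(z)|\le C\e^3|z|+C\e^5\,.
\]
So \eqref{virial} and Young's inequality imply
\begin{equation}\label{centered}
D(\Om_j)+\e_j^2\int_{\Om_j}|z(x)|^2=o(\e_j^4)\,|\Om_j|\,.
\end{equation}
Since $|p|^2\le1-2\theta$, in $\Om_j$ we have $|x|\le|z(x)|+\e_j\,(1+|\de|+C\e_j)$. By \eqref{centered} and \eqref{poincare}, for each $\tau>0$ the part of $\Om_j$ outside $\{|x|\le(1+\tau)\e_j\}$ has volume $o(|\Om_j|)$. Hence $|\Om_j|\le(1+o(1))\,|\mathbb B|\,\e_j^n$.

By \eqref{poincare} we also have $\e_j\,\Hh^{n-1}(\Si_j)=(n+o(1))\,|\Om_j|$. The Euclidean isoperimetric inequality then gives $|\Om_j|\ge(1-o(1))\,|\mathbb B|\,\e_j^n$. Thus $\Om_j/\e_j$ converges to the unit ball in volume and in perimeter.

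The rescaled boundaries have mean curvature $n-1$. By the monotonicity formula and Allard's theorem, they converge smoothly to the unit sphere. We can therefore choose points $z_j=o(\e_j)$ such that $\Si_j$ is a small radial graph about $z_j$ whose graph function is orthogonal to linear functions. By the uniqueness in Lemma \ref{lemma bubbles}, $\Si_j=\pa E_{z_j}$ and $F_{\e_j}(z_j)=0$. So $\Si_j$ is one of Ye's spheres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ball}]
We take $\rho=1$. By \eqref{scalar}, $\mathcal M'>0$ for $r>0$. By \eqref{Mprime}, the function $h^{n-2}(h\,h''+1-(h')^2)$ has derivative $h^n\mathcal M'/2$. It vanishes at $r=0$, so (H4) holds.

\medskip

\noindent{\it The foliation}: If $\tilde g$ is close to $g$, its scalar curvature has a non-degenerate maximum near the center. Ye's spheres around this point exist and form a foliation for $\e\le\e_0$, where $\e_0$ is small and independent of $\tilde g$. For $\tilde g=g$ they are slices, by uniqueness and symmetry. We construct the perturbed slices for $t$ ranging from $\e_0/4$ to a value slightly above $b$. If $\tilde g$ is close enough to $g$, Ye's spheres with $\e\in[\e_0/2,\e_0]$ are small graphs over slices, and hence are perturbed slices. The two families thus form one foliation.

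\medskip

\noindent{\it Uniqueness}: Let $g_j\to g$, and let $\Si_j\subset\{r\le b\}$ be CMC hypersurfaces for $g_j$. It suffices to show that a subsequence consists of leaves.

If $H_j$ is bounded, we repeat the proof of Theorem \ref{thm bounded} without $N_{a_0}$, multiplying the test fields by cutoffs that vanish near the center. The measure $\mu$ has no atom at the center, by the monotonicity formula. The identity $Y=X$ now follows from the smoothness of $\phi$ at the center. So a subsequence converges smoothly to a slice $N_t$ with $t>0$. The leaves for $g_j$ near $N_t$ converge smoothly to slices too. By the local uniqueness of perturbed slices, $\Si_j$ is eventually a leaf.

If $H_j\to\infty$, let $o_j$ be the maximum point of $R_j$. Subtracting from $X$ a small field that is constant in Cartesian coordinates, we obtain $X_j\to X$ with $X_j(o_j)=0$. The function $X_j(R_j)$ vanishes together with its gradient at $o_j$, and it converges smoothly to $X(R)$. Hence \eqref{nondeg} holds for $X_j$ and $R_j$ on a neighborhood of $\{r\le b\}$, uniformly in $j$, with $|x|$ replaced by the distance from $o_j$. The proof of Theorem \ref{thm local}(b) shows that $\Si_j$ is eventually one of Ye's spheres.
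\end{proof}

\begin{proof}[Proof of Theorem \ref{thm condensation}]
Set $\e_j=(n-1)/H_j$ and $m_j=D(\Om_j)+\e_j^2|\Om_j|$. By Lemma \ref{lemma admissible}, $\Om_j$ also converges to $\Gamma$ in Hausdorff distance. Along a subsequence, $D(\Om_j)/m_j\to d\in[0,1]$. By \eqref{force}, $\E(\Om_j)/m_j\to d$ as well.

Let $\mu_j$ be the image, under the center map, of the volume measure of $\Om_j$ multiplied by $\e_j^2/(2(n+2)\,m_j)$. Along a subsequence, $\mu_j$ converges to a measure $\mu$ on $\Gamma$ with mass $(1-d)/(2(n+2))$.

By \eqref{T1}, the distributions $A\mapsto[\T_A](\Om_j)/m_j$ are bounded in the dual of some $C^l$. A subsequential limit $\sigma$ satisfies $|\sigma(A)|\le C_n\,d\,\sup_\Gamma|A^{\rm sym}|$. So $\sigma$ is a symmetric tensor-valued measure on $\Gamma$ with $|\sigma|(\Gamma)\le C_n\,d$. By \eqref{T2}, $\tr\sigma\ge0$ and $\tr\sigma(\Gamma)\ge c_n\,d$. In particular, $\sigma$ and $\mu$ are not both zero. Finally, \eqref{balance} follows by dividing \eqref{T3} by $m_j$ and using \eqref{force}.
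\end{proof}

\appendix

\section{Condition \eqref{SC} and models in General Relativity}\label{app}
The deSitter--Schwarzschild and Reissner--Nordstr\"om manifolds belong to $\B_n$ \cite{Br}. The former have constant scalar curvature, and \eqref{SC} is trivially true for all their perturbations with constant scalar curvature. For the latter, $R$ is a positive multiple of $h^{2-2n}$ when the charge is not zero; see \cite[Appendix A]{MS}. Hence $\pa_rR<0$ on $M^\circ$.

Consider now a slice of constant time in the Kerr spacetime with mass $m>0$ and rotation parameter $\mathsf a$, in Boyer--Lindquist coordinates $(\varrho,\vartheta,\varphi)$. As $\mathsf a\to0$, its metric converges smoothly to the Schwarzschild metric on compact subsets of $\{\varrho>2m\}$. The slice is maximal, so its scalar curvature is the squared norm of its second fundamental form. With lapse $\ell$ and shift $-\varpi\,\pa_\varphi$, this gives
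\[
R=\frac{g_{\varphi\varphi}}{2\ell^2}\,|d\varpi|^2\,,\qquad\varpi=\frac{2m\,\mathsf a\,\varrho}{(\varrho^2+\mathsf a^2)^2-\mathsf a^2(\varrho^2-2m\varrho+\mathsf a^2)\sin^2\vartheta}\,.
\]
Thus $R=\mathsf a^2\,\Psi\sin^2\vartheta$, where $\Psi$ is smooth, jointly in $\mathsf a$ and the point, and equals $18\,m^2\varrho^{-6}$ when $\mathsf a=0$. On a compact subset of $\{\varrho>2m\}$, and for small $\mathsf a$, it follows that
\[
-\pa_\varrho R\ge c\,\mathsf a^2\sin^2\vartheta\,,\qquad|\nabla R|^2\le C\,\mathsf a^4\sin^2\vartheta\,.
\]
So \eqref{SC} holds with $\Lambda$ independent of $\mathsf a$. By Theorem \ref{thm main}, {\it if $2m<\varrho_1<\varrho_2$ and $|\mathsf a|$ is small enough, then every CMC surface in the region $\{\varrho_1\le\varrho\le\varrho_2\}$ of the Kerr slice is a leaf of the foliation by perturbed coordinate spheres.}

\end{document}
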